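\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amscd}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Rr}{\mathcal{R}}
\newcommand{\Mm}{\mathcal{M}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Bl}{Bl}

\begin{document}
\title{Strong resolution by $F$--nilpotent singularities}
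\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a variety $X$ over an algebraically closed field of characteristic $p>0$ we construct a projective birational morphism $X'\to X$, an isomorphism over the whole smooth locus, such that $X'$ is normal and $F$--nilpotent. Thus, for any embedding of $X'$ in a smooth variety, local cohomology with support in $X'$ is concentrated in one degree, where it is the intersection homology $D$--module. There is no restriction on $p$ or on the dimension.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a closed subvariety of codimension $c$ in a smooth variety $M$, over an algebraically closed field $k$ of characteristic $p>0$. Blickle \cite{Bli} proved that $\Hh^c_X(\Oo_M)$ has a unique simple $\mathcal D_M$--submodule, the intersection homology module $\Ll(X,M)$, and described it by tight closure. If $X$ is smooth, or just $F$--rational, then
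\begin{equation}\label{eq.star}
\Hh^c_X(\Oo_M)=\Ll(X,M)\quad\text{and}\quad \Hh^i_X(\Oo_M)=0\ \text{ for } i\neq c. \tag{$*$}
\end{equation}
Condition \eqref{eq.star} does not depend on $M$. The varieties which satisfy it are called \emph{$F$--nilpotent} \cite{BB05,ST,DW}. They are the varieties which are $F$--rational up to Frobenius nilpotence, and also those on which $\Fp[\dim X]$ is the intersection complex \cite{BBLSZ}.

In characteristic zero, the theory of intersection homology relies throughout on Hironaka's theorem. Its strong form, which leaves the smooth locus untouched, is what provides good compactifications of smooth varieties. We ask whether the singularities that \eqref{eq.star} detects can be removed in the same strong sense in characteristic $p$. They can.

\begin{theorem*}
Let $X$ be a $k$--variety and let $U\subseteq X$ be a nonempty smooth open subset. There is a blow-up $X'\to X$, with center disjoint from $U$, such that $X'$ is normal and $F$--nilpotent. Moreover $\Fp=\varinjlim Rg_*\Fp$, where $g$ runs through all proper birational morphisms to $X'$.
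\end{theorem*}

\begin{cor*}
Every smooth $k$--variety has a normal $F$--nilpotent compactification, and these are cofinal among all its compactifications.
\end{cor*}

Resolution by smooth varieties is known in dimension at most three \cite{CP}. For $p$ large relative to the dimension, a proof is sketched by Perry and Schreieder \cite{PS}. The preprint \cite{Tian} proposes a proof in general, which we have neither verified nor used. Two established substitutes apply to every $p$ and every dimension. The first is Macaulayfication, due to Kawasaki \cite{Kaw}, with a strong form by \v Cesnavi\v cius \cite{Ces} and a normal form by MacBrough \cite{Mac}. It gives the vanishing in \eqref{eq.star} but not the simplicity, which already fails for the cone over an ordinary plane cubic. The second is de Jong's theorem on Galois alterations \cite{dJ}, which yields quotient singularities after a purely inseparable extension of the function field. It does not preserve the smooth locus, and wild quotient singularities need not be $F$--nilpotent.

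The proof has three steps. First, we choose a small open set $V\subseteq U$. We show that it has arbitrarily large compactifications $Y=Z/G$, where $Z$ is smooth and every nontrivial element of $p$--power order in $G$ has a divisor as its fixed locus. Such quotients are $F$--nilpotent. Second, $Y\to X$ modifies $U$ along $W=U-V$, and we undo this by contracting the offending divisors inside a thin tube around $W$. This creates cone-like singularities on the boundary of $W$. Third, we show that these are $F$--nilpotent if the tube is thin enough and the closure of $W$ has been prepared, by induction, to carry the right cohomology.

The first step follows the fibration method of de Jong and Abramovich \cite{dJ,AdJ}, with stable maps as in \cite{AO,AV}. To keep all covers \'etale over $V$ we add $p$th powers to equations, a device used by Kedlaya \cite{Ked} and Achinger \cite{Ach}. Lemma \ref{lem.fib} is a geometric variant of Achinger's Bertini theorem. Proposition \ref{prop.smooth} is akin to purity for tame cohomology, which is derived from resolution in \cite{HS}. Its reduction to the line over a valuation ring parallels the rigid analytic arguments used in \cite{MRS}.

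Section 2 recalls $F$--nilpotence and treats quotients. Sections 3 and 4 supply the geometric and the cohomological tools. The theorem is proved in Section 5.

\section{Background on $F$--nilpotent singularities}

Throughout, $k$ is algebraically closed of characteristic $p>0$. Schemes of finite type over $k$ are separated, varieties are integral, and closed subsets carry the reduced structure. A \emph{$p$--element} of a group is an element of $p$--power order. We write $A_\perf=\varinjlim_F A$.

Let $U$ be a dense open subset of a reduced scheme $X$ of finite type. A \emph{$U$--modification} is a proper morphism $X'\to X$ which is an isomorphism over $U$, with $X'$ reduced and $U$ dense in $X'$. A blow-up with center disjoint from $U$ is called \emph{$U$--admissible}. Admissible blow-ups are closed under composition and are cofinal among $U$--modifications \cite{RG}.

\begin{defn}
A local domain $(A,\m)$ of dimension $c$ is \emph{$F$--nilpotent} if every element of $H^i_\m(A)$ for $i<c$, and of the tight closure $0^*_{H^c_\m(A)}$, is killed by a power of Frobenius. A variety is $F$--nilpotent if its local rings at closed points are.
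\end{defn}

We use the following standard facts; see \cite{Bli,BB11} and \cite[Section 2]{DW}. Let $\Spec A$ be a variety of dimension $n$ with function field $K$. The canonical module $\omega_A$ is a submodule of $\Omega^n_K$, stable under the Cartier operator $C$.
\begin{enumerate}
\item[(F1)] The modules $C^e(\omega_A)$ stabilize to a module $\sigma_A$. There is a smallest nonzero $C$--stable $A$--submodule $\tau_A$ of $\Omega^n_K$, the parameter test module, and $\tau_A\subseteq\sigma_A$. Both commute with localization. If $A$ is regular, both equal $\Omega^n_A$, and for each $g\ne0$ in $A$ there is an $e$ with $C^e(g\,\Omega^n_A)=\Omega^n_A$.
\item[(F2)] $A$ is $F$--nilpotent at a point if and only if, at that point, $\sigma_A=\tau_A$ and the Cartier modules $H^{-j}(\omega_A^\bullet)$ with $j<n$ are nilpotent. Both conditions are open.
\item[(F3)] Let $(R,\m)$ be the local ring at a generic point of the locus where the second condition of (F2) fails. Then the modules $H^i_\m(R_\perf)$ with $i<\dim R$ are finite dimensional vector spaces over the residue field of $R_\perf$, and are not all zero.
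\end{enumerate}
For (F3), recall that the stable image of a Cartier module has radical annihilator. By local duality, the quotient of $H^i_\m(R)$ by its nilpotent part is therefore a finite dimensional $R/\m$--vector space. Now pass to the limit under Frobenius.

\subsection{Quotients}

\begin{prop}\label{prop.quot}
Let $Z$ be a normal, quasi-projective, $F$--nilpotent variety and $G$ a finite group of automorphisms of $Z$. Suppose that the fixed locus of every $p$--element $g\neq1$ is the support of an effective Cartier divisor, possibly empty. Then $Z/G$ is $F$--nilpotent.
\end{prop}

\begin{proof}
Let $(A,\m)$ be a local ring of a variety and $B$ a finite extension domain whose local rings are $F$--nilpotent. The tight closure of zero over $A$ maps into that over $B$. So $A$ is $F$--nilpotent as soon as all maps $H^i_\m(A_\perf)\to H^i_\m(B_\perf)$ are injective.

If $A$ is normal and the degree is prime to $p$, the trace gives this injectivity. We may thus replace $G$ by a Sylow $p$--subgroup. Let $g$ be central of order $p$. The fixed locus of $h\notin\langle g\rangle$ on $Z/\langle g\rangle$ is the image of the union of the fixed loci of the $hg^i$. Taking norms shows that it supports a Cartier divisor. By induction we may assume that $G=\langle g\rangle$.

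Let $A$ be a local ring of $Z/G$, of dimension $c$, and $B$ the semilocal ring of $Z$ above it. Put $R=A_\perf$ and $S=B_\perf$, so that $R=S^G$. The radical ideal of the fixed locus in $S$ has the form $J=(f^{1/p^\infty})$. Put $I=J\cap R$. The ideal $\Tr(S)$ is closed under $p$th roots and has the same zero set as $I$, so it equals $I$. Hence $\Tr(J)\supseteq I\cdot \Tr(S)=I^2=I$.

Put $\delta=g-1$, so that $\delta^{p-1}=\Tr$. It follows that $\delta^i$ maps $\ker(\delta^{i+1}|_J)$ onto $I$ for $0\le i<p$. Thus $J/I$ is an iterated extension of copies of $I$. Also $S/R=J/I$, since every $s\in S$ is congruent modulo $J$ to the $p$th root of its norm.

As $J$ is a direct limit of free $S$--modules, $H^i_\m(J)=0$ for $i<c$. Suppose that $i<c$ is minimal with $H^i_\m(I)\ne0$. Then $H^{i-1}_\m(J/I)=0$, so $H^i_\m(I)$ injects into $H^i_\m(J)=0$, which is absurd. So $I$, and with it $S/R$, has no local cohomology in degrees less than $c$. The required injectivity follows.
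\end{proof}

\section{Galois compactifications}

This section produces group actions to which Proposition \ref{prop.quot} applies. It is essential that $V$ is not shrunk when $X$ is enlarged.

\begin{theorem}\label{thm.galois}
Let $V\to\Aff^n$ be a connected finite \'etale cover, and $X$ a proper variety containing $V$ as an open subset. There are a connected finite \'etale cover $V'\to V$, Galois over $\Aff^n$, and a smooth projective compactification $Z$ of $V'$ to which the Galois action extends, such that:
\begin{enumerate}
\item $Z-V'$ is a strict normal crossings divisor, and $V'\to X$ extends to $Z$;
\item the fixed locus of every $p$--element $g\ne1$ of the Galois group is a union of components of $Z-V'$.
\end{enumerate}
\end{theorem}

Replace $V$ by its Galois closure, with group $G$. Replace $X$ by a sufficiently large equivariant $V$--admissible blow-up of the normalization of $\PP^n$ in $V$. So for the rest of this section $X$ is a projective $G$--variety, and we assume $n\ge1$.

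\subsection{A fibration by curves}

\begin{lem}\label{lem.fib}
There is a morphism $\Aff^n\to S=\Aff^{n-1}$ such that $V$ is the complement of disjoint sections in a smooth projective family $C\to S$ of connected curves. The action of $G$ and the morphism $V\to X$ extend to $C$.
\end{lem}

\begin{proof}
This is clear for $n=1$, so let $n\geq2$. Let $L=\{x_0=0\}\subset\PP^n$ be the hyperplane at infinity and put $u=x_0/x_n$. Choose an affine open set $\Omega\subseteq\{x_n\ne0\}$ which meets $L$ and has two properties. First, over $\Omega$ the map $V\to X$ extends to the normalization of $\PP^n$ in $V$. Second, over $\Omega-L$ the cover is given by a monic polynomial $\Phi\in\Oo(\Omega)[T]$ whose discriminant is $u^\delta$ times a unit.

Let $m>2\delta+2$ be a multiple of $p$. For $1\le i\le n-1$ put
\[
F_i=x_0^{m-1}x_{i+1}+x_ix_n^{m-1}+g_i^p,
\]
where the $g_i$ are general forms of degree $m/p$. Since $\dim(L-\Omega)\le n-2$, all common zeros of the $F_i$ on $L$ lie in $\Omega$. Let $c_1,\dots,c_{n-1}$ be coordinates on $S$ and consider
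\[
C_0=\{F_i=c_ix_0^m,\ 1\le i\le n-1\}\subseteq \PP^n\times S .
\]
Its part with $x_0\ne0$ is $\Aff^n$, mapped to $S$ by the functions $f_i=F_i(1,x_1,\dots,x_n)$. We have
\[
df_i=dx_{i+1}+x_n^{m-1}dx_i-x_ix_n^{m-2}dx_n .
\]
Where $x_n\ne0$ these forms are independent modulo $dx_n$. Where $x_n=0$ they are $dx_2,\dots,dx_n$. So $\Aff^n\to S$ is smooth.

Let $z\in L$ be a common zero of the $F_i$; there is at least one. The function $\varphi_i=F_i/x_n^m$ has differential $d(x_i/x_n)$ at $z$. So $u,\varphi_1,\dots,\varphi_{n-1}$ are parameters at $z$, and $C_0$ is given by $\varphi_i=c_iu^m$. The completion of $C_0$ along $z\times S$ is therefore $k[c][[u]]$. Over this ring, $\Phi$ is congruent modulo $u^m$ to its specialization $\Phi_0\in k[[u]][T]$ at $c=0$.

Let $R_0=\prod_jk[[v_j]]$ be the normalization of $k[[u]][T]/(\Phi_0)$, and let $\theta$ be the class of $T$. Then $\Phi_0'(\theta)$ divides $u^\delta$. By Newton's method $\Phi$ has a root $\theta'\equiv\theta \bmod u^{m-\delta}$ in $R=\prod_jk[c][[v_j]]$. The determinant of the powers $\theta^i$, $i<\deg\Phi$, with respect to a basis of $R_0$ divides $u^\delta$. Passing to $\theta'$ changes it only by a unit. Thus $R$ is the normalization of $k[c][[u]][T]/(\Phi)$.

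It follows that the normalization $C$ of $C_0$ in $V$ is smooth over $S$, and that $C-V$ is a nonempty disjoint union of sections. The Stein factorization of $C\to S$ is a connected \'etale cover with a section, so the fibers are connected. The choice of $\Omega$ gives the morphism $C\to X$.
\end{proof}

\subsection{Nodal models}

Let $(O,\m)$ be a local ring and $\Lambda$ a valuation ring of its residue field. We write $\Lambda_O$ for the preimage of $\Lambda$ in $O$. Every local ring of the inverse limit of all $U$--modifications of a variety has the form $\Lambda_O$. Here $O$ is a local ring of $U$, and $\Spec O$ is the preimage of $U$ in $\Spec \Lambda_O$; see \cite[Sections 2.2 and 3.4]{Tem}.

\begin{lem}\label{lem.ext}
Let $S$ be a smooth affine variety, $\Mm$ a proper algebraic stack over $k$ with finite diagonal, and $S\to\Mm$ a morphism. There is a connected finite \'etale cover $S'\to S$ such that $S'\to\Mm$ extends to a normal projective compactification $\ol S$ of $S'$.
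\end{lem}

\begin{proof}
As the diagonal is finite, an isomorphism between two maps from a normal scheme to $\Mm$ extends uniquely from any dense open subset. So the existence of an extension is \'etale local on $\ol S$. Let $\Spec R$ be the universal cover of $S$, and form the inverse limit of all pairs $(S',\ol S)$. By compactness it is enough to extend the map over the strict henselization $A$ of each local ring of this limit.

Such a local ring is $\Lambda_O$, where $(O,\m)$ is a local ring of $R$ and $\Lambda$ is a valuation ring of $\kappa=O/\m$. We may assume $\Lambda\ne\kappa$. Among a finite set of generators of $\Oo(S)$, let $b$ have the largest absolute value. Then $\kappa=\Lambda[b]$, so the powers of $|b|$ are unbounded.

We claim that $\kappa$ is dense in its separable closure, for any extension of the valuation. Let $\alpha\in\kappa^{\rm sep}$, and let $g\in R[T]$ reduce to a nonzero scalar multiple of its minimal polynomial. For $r>\deg g$ the polynomial
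\[
P(T)=T^{pr}+b^{pN}g(T)^p+T
\]
is monic with derivative $1$, so it splits over $R$. The constant coefficient $a_0$ of $P(\alpha+T)$ does not depend on $N$, while the coefficient $a_p$ of $T^p$ is unbounded as $N$ grows. Some root $\beta$ of $P$ satisfies $|\beta-\alpha|^p\le|a_0/a_p|$. This proves the claim. By Krasner's lemma, the fraction field $\kappa'$ of $\Lambda^{\rm sh}=A/\m A$ is separably closed.

The ideal $\m A$ is divisible by every element of $\Lambda_O-\m$. Hence $O'=A\otimes_{\Lambda_O} O$ is a henselian local ring with maximal ideal $\m A$ and residue field $\kappa'$, and $A$ is the preimage of $\Lambda^{\rm sh}$ in $O'$.

Let $M\to\Mm$ be a smooth cover by an affine scheme, and put $T=M\times_\Mm\Spec O'$. The stack $\Mm$ also has a finite cover by a proper scheme \cite[Theorem 2.7]{EHKV}. So its given $\ol\kappa$--point extends over the valuation ring $\ol\Lambda$ of $\ol\kappa$, and the extension lifts to $M$. Thus the points of $T(\ol\kappa)$ which map into $M(\ol\Lambda)$ form a nonempty set, open for the valuation topology. Since $T$ is smooth and $\kappa'$ is separably closed and nontrivially valued, this set contains a $\kappa'$--point. Lift it to $T(O')$. The resulting homomorphism $\Oo(M)\to O'$ has image in $A$, and gives the extension.
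\end{proof}

Return to $C\to S=\Aff^{n-1}$, marked by the sections $C-V$. A \emph{model} consists of the following data: a connected finite \'etale Galois cover $S'\to S$ with group $\Gamma$; a normal projective $\Gamma$--equivariant compactification $\ol S$ of $S'$; and a $G\times\Gamma$--equivariant extension of $C\times_SS'$ to a projective marked nodal curve $\ol C\to\ol S$.

\begin{prop}\label{prop.model}
There is a model with a morphism $\ol C\to X$ extending the given one, such that for every closed point $s\in\ol S$ and every $p$--element $\gamma\in G\times\Gamma$ fixing $s$:
\begin{enumerate}
\item[(a)] $\gamma$ does not exchange the two branches of a node of $\ol C_s$;
\item[(b)] if $\gamma$ fixes a smooth unmarked point of $\ol C_s$, then it fixes pointwise the component through that point.
\end{enumerate}
\end{prop}

\begin{proof}
Stable maps of given genus, degree and number of markings to a projective scheme form a proper algebraic stack with finite diagonal \cite{AO}, \cite[Theorem 1.4.1]{AV}. Apply Lemma \ref{lem.ext} to the family of stable maps $C\to X$. Enlarge $S'$ and $\ol S$ so that they are Galois and equivariant. The group action extends to the curve, because isomorphisms of stable maps extend over a normal base. This gives a model $\ol C_1\to X$. The same argument, with a new target, shows that an equivariant blow-up of a model with center over $\ol S-S'$ is dominated by another model.

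To compare a fiber of a model with a fiber of a model it dominates, pull both back to a discrete valuation ring whose generic point maps to $S'$. We obtain a birational morphism of semistable surfaces. It contracts some trees of smooth rational curves in the closed fiber and is an isomorphism elsewhere.

Let $\ol C_2$ dominate the blow-up of the ideal $J$ of the relative singular locus of $\ol C_1$. At a node $xy=t^a$ of the surface we have $J=(x,y)$, and the normalized blow-up has exactly one exceptional curve. So over each node of $\ol C_1$ lies a tree with exactly one component on which $J\Oo_{\ol C_2}$ has positive degree. A tree over a smooth point also has a distinguished component, namely the one where it is attached. An automorphism of a tree which fixes a vertex inverts no edge. Hence $\ol C_2$ satisfies (a). For the same reason so does every model dominating it.

Let $\mathfrak d$ be the ideal of the boundary of the base of $\ol C_2$. For each group element $\gamma$ let $J_\gamma$ be the ideal of its fixed locus on $\ol C_2$. Let $\ol C$ be a model dominating the blow-up of $\prod_\gamma(J_\gamma+\mathfrak d)$. We check (b) at a smooth unmarked point $y\in\ol C_s$ fixed by $\gamma\neq1$. The action on $V\times_SS'$ is free, so $s\notin S'$. Let $E$ be the component through $y$.

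If $E$ is contracted in $\ol C_2$, then $E\cong\PP^1$. By (a) for $\ol C_2$, the element $\gamma$ fixes each point where the tree containing $E$ is attached to the rest of the curve. So it fixes a node on $E$. A $p$--element of $\mathrm{PGL}_2(k)$ with two fixed points is trivial.

If $E$ is not contracted, the two surfaces are isomorphic near $y$. Let $\gamma_2$ be the image of $\gamma$ in the group of $\ol C_2$. The ideal $J_{\gamma_2}+\mathfrak d$ is invertible near $y$ and vanishes at $y$, so it vanishes along a curve through $y$. This curve lies in the closed fiber, so it is $E$, and $E$ is fixed pointwise.
\end{proof}

\subsection{The induction}

A \emph{toroidal} variety is one which, together with a given boundary divisor, is \'etale locally toric. A toroidal modification is the normalized blow-up of a locally monomial ideal.

\begin{lem}\label{lem.tor}
Let $\gamma$ be an automorphism of $p$--power order of a toroidal variety. Suppose that $\gamma$ fixes a closed point $z$ and preserves each branch of the boundary at $z$. Then $\gamma$ fixes every point over $z$ in every equivariant toroidal modification.
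\end{lem}

\begin{proof}
The automorphism multiplies each Laurent monomial by a unit. The value of this unit at $z$ is a $p$--power root of unity, hence $1$. Laurent monomials give coordinates on the charts of the fiber.
\end{proof}

On a smooth variety with normal crossings boundary, the hypothesis on branches holds whenever $\gamma$ fixes one branch through $z$ pointwise. Indeed, the other branches are distinguished by their traces on that one.

\begin{proof}[Proof of Theorem \ref{thm.galois}]
We use induction on $n$, the case $n=0$ being trivial. Take a model as in Proposition \ref{prop.model}. For $1\neq\gamma\in G\times\Gamma$ let $\nu_\gamma(s)$ be the number of components of $\ol C_s$ fixed pointwise by $\gamma$. These functions are constructible and vanish on $S'$. Choose finitely many closed subsets of $\ol S-S'$ such that all level sets of the $\nu_\gamma$ are Boolean combinations of them. Apply the induction hypothesis to $S'$ and to the blow-up of $\ol S$ in the product of their ideals. We obtain $S''\subseteq Z_S$ with group $\Gamma''$, and each $\nu_\gamma$ is constant on each stratum of $Z_S$.

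Put $V'=V\times_SS''$ and $Z_1=\ol C\times_{\ol S}Z_S$. Then $V'$ is connected, and it is Galois over $\Aff^n$ with group $G\times\Gamma''$. The variety $Z_1$ is toroidal with boundary $Z_1-V'$, since its nodes have equations $xy=\text{monomial}$. Let $\gamma=(g,h)\ne1$ be a $p$--element. By (a) and the remark after Lemma \ref{lem.tor}, $\gamma$ preserves all boundary branches at its fixed points.

We claim that the fixed locus of $\gamma$ is a union of strata of $Z_1$. It lies over the fixed locus of $h$, which is a union of strata of $Z_S$. Let $T$ be one of these. The nodes, the marked points and the irreducible components of the fibers over $T$ each form a finite \'etale $T$--scheme. In the first two, the fixed locus is open and closed. In the third, the pointwise fixed components form a closed subset with fibers of constant cardinality, so it is open as well. By (b) there are no other fixed points over $T$. This proves the claim.

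Blow up the product of the ideals of the fixed loci of all $p$--elements $\gamma\ne1$, and normalize. Then apply functorial toroidal resolution (\cite{Niz}, \cite[Section 3.4]{IT}). This gives an equivariant toroidal modification $Z\to Z_1$ satisfying (1). By Lemma \ref{lem.tor} each fixed locus on $Z$ is the preimage of the fixed locus on $Z_1$. It is therefore a divisor in the boundary.
\end{proof}

\section{The cohomology of modifications}

In this section cohomology is \'etale, with coefficients in $\Fp$, and we use proper base change freely. For an integral, quasi-compact, separated $\Fp$--scheme $X$ put
\[
\Rr_X=\varinjlim R\pi_*\Fp ,
\]
where $\pi$ runs through the blow-ups of nonzero finitely generated ideals. For a dense open subset $U$ of a reduced scheme $X$ of finite type over $k$, let $\Rr_{U/X}$ be the same limit over the $U$--modifications. We call $X$ \emph{acyclic} if $\Fp=\Rr_X$, and \emph{$U$--acyclic} if $\Fp=\Rr_{U/X}$.

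Note that $\Rr_{U/X}=R\pi_*\Rr_{U/X'}$ for every $U$--modification $\pi:X'\to X$, and similarly for $\Rr_X$. Note also that if $W\subseteq U$ is closed, every $W$--admissible blow-up of $\ol W$ is the strict transform of $\ol W$ under a $U$--admissible blow-up of $X$.

\subsection{Smooth varieties}

\begin{lem}\label{lem.limit}
Let $\pi_i:X_i\to X$ be a cofiltered system of blow-ups of an integral scheme as above. If all local rings of $\varprojlim X_i$ are acyclic, then $\Rr_X=\varinjlim R\pi_{i*}\Fp$.
\end{lem}

\begin{proof}
Let $K_i$ be the cone of $\Fp\to\Rr_{X_i}$. Take a compatible system of geometric points of the $X_i$, and let $A$ be the corresponding local ring of the limit. Every blow-up of $\Spec A$ is the limit of blow-ups of local rings of the $X_i$. So the limit of the stalks of the $K_i$ is a stalk of the cone of $\Fp\to\Rr_{\Spec A}$, and it vanishes.

The support of a section of an \'etale sheaf is closed. By compactness, every section of a cohomology sheaf of $K_i$ over a quasi-compact \'etale open therefore dies at a later stage. Hence $\varinjlim R\pi_{i*}K_i=0$.
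\end{proof}

\begin{lem}\label{lem.poly}
{\rm(1)} If $A\to A'$ is an ind-\'etale map of domains, then $\Rr_{\Spec A'}$ is the pullback of $\Rr_{\Spec A}$.

{\rm(2)} Polynomial rings over a valuation ring $\Lambda$ of characteristic $p$ are acyclic.
\end{lem}

\begin{proof}
(1) Apply Lemma \ref{lem.limit} to the pullbacks of the blow-ups of $\Spec A$. The local rings of their limit are ind-\'etale over valuation rings. They are thus valuation rings, which have no nontrivial blow-ups.

(2) We first show that $\PP^1_\Lambda$ is acyclic at a given geometric point $x$. By (1) we may assume that $\Lambda$ is strictly henselian and that $x$ lies in the closed fiber. Let $B\to\PP^1_\Lambda$ be a blow-up. Its closed fiber $B_0$ is a curve, and its fiber $B_x$ over $x$ is connected because $\PP^1_\Lambda$ is normal. Curves over a separably closed field have $p$--cohomological dimension at most one. So $H^j(B_x)=0$ for $j>1$, and $H^1(B)=H^1(B_0)$ surjects onto $H^1(B_x)$.

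It remains to kill a given $\ZZ/p$--torsor on $B$. On the generic fiber $\PP^1_K$ it is pulled back from the fraction field $K$ of $\Lambda$. It is trivial there, because $B$ has a $\Lambda$--point. The closure of a generic section of the torsor is finite and birational over $B$. The torsor becomes trivial on any blow-up which dominates this closure.

For $\Aff^r_\Lambda$ use the blow-ups $B\times\Aff^1$, where $B$ is a blow-up of $\Aff^{r-1}_\Lambda$. The local rings of their limit are local rings of affine lines over valuation rings. By Lemma \ref{lem.limit}, $\Rr_{\Aff^r_\Lambda}$ is the pullback of $\Rr_{\Aff^{r-1}_\Lambda}$, and we conclude by induction.
\end{proof}

\begin{prop}\label{prop.smooth}
Let $U$ be a nonempty smooth open subset of a variety $X$. Then $U$ is acyclic and $\Rr_{U/X}=\Rr_X$.
\end{prop}

\begin{proof}
Let $(O,\m)$ be a local ring of $U$ and $\Lambda$ a valuation ring of $\kappa=O/\m$. We show that $\Lambda_O$ is acyclic. The case $\Lambda=\kappa$ then gives the first claim, and Lemma \ref{lem.limit} gives the second.

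Suppose that $O\to O'$ is local and essentially \'etale, with trivial residue extension. We claim that the same holds for $\Lambda_O\to\Lambda_{O'}$. Write $O'$ as the localization at $(\m,T)$ of $O[T]/(f)$, where $f=a_0+T+a_2T^2+\cdots$ and $a_0\in\m$. Replacing $f$ by $f(\mu T)/\mu$ for a suitable $\mu\in\Lambda_O-\m$, we may assume that all $a_i$ lie in $\Lambda_O$. Let $A$ be the localization of $\Lambda_O[T]/(f)$ at the closed point $T=0$. It is essentially \'etale over $\Lambda_O$, and $A/\m A=\Lambda$. The ideal $\m A$ is divisible by every element of $\Lambda_O-\m$. So $A\otimes_{\Lambda_O} O$ is local with maximal ideal $\m A$, and it equals $O'$. Thus $A=\Lambda_{O'}$, as claimed.

Lift a separating transcendence basis of $\kappa/k$ to obtain a subfield $k(y)\subseteq O$. Let $O'$ be the localization of $O\otimes_{k(y)}\kappa$ at the kernel of the natural map to $\kappa$. It is essentially \'etale, with trivial residue extension, over both $O$ and a ring $O''=\kappa[x_1,\dots,x_r]_{(x)}$. By Lemma \ref{lem.poly}(1) we may replace $O$ by $O''$. Now $\Lambda_{O''}$ is a localization of the filtered union of the polynomial rings $\Lambda[x_1/\mu,\dots,x_r/\mu]$ with $0\ne\mu\in\Lambda$. So Lemma \ref{lem.poly}(2) applies.
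\end{proof}

\subsection{Tubes}\label{sec.tubes}

Let $X$ be reduced and of finite type, $D$ an effective Cartier divisor, $U=X-D$, and $I$ a coherent ideal. Let $\pi:Y\to X$ be the blow-up of $I$. Let $W$ be the zero set of $I$ in $U$, and put $Y^\circ=\pi^{-1}(U)$ and $H=\pi^{-1}(W)$. Denote the closures by $\ol W\subseteq X$ and $\ol H\subseteq Y$. Let $X_N$ and $Y_N$ be the blow-ups of $X$ and $Y$ in $I+\Oo(-ND)$. We write $\lambda$ for a local equation of $D$.

\begin{lem}\label{lem.tube}
For $N\gg0$ the closures of $W$ in $X_N$ and of $H$ in $Y_N$ map isomorphically to $\ol W$ and $\ol H$. They are the zero sets of $I/\lambda^N$ in the charts $\Spec\Oo_X[I/\lambda^N]$ and $\Spec\Oo_Y[I/\lambda^N]$. The morphism $Y_N\to X_N$ is an isomorphism outside $\ol W$, and the preimage of $\ol W$ is $\ol H$.
\end{lem}

\begin{proof}
On $X_N$ the ideal $I$ is the product of an invertible ideal and an ideal $\mathfrak v$. The latter is generated by $I/\lambda^N$ on the stated chart and is the unit ideal elsewhere. So $Y_N$ is the blow-up of $\mathfrak v$. The subscheme defined by $\mathfrak v$ maps to $X$ by a closed immersion, whose image contains $W$. For $N\gg0$ we have $\lambda^N\in I$ on $X-\ol W$, so this image is $\ol W$ as a set. The same argument applies on $Y$.
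\end{proof}

\begin{prop}\label{prop.mv}
The following square of complexes on $X$ is homotopy cartesian.
\[
\begin{CD}
\Rr_{U/X} @>>> R\pi_*\Rr_{Y^\circ/Y}\\
@VVV @VVV\\
\Rr_{W/\ol W} @>>> R\pi_*\Rr_{H/\ol H}
\end{CD}
\]
\end{prop}

\begin{proof}
Consider pairs consisting of a $U$--modification $X'$ of $X$ and a $Y^\circ$--modification $Y'$ of $Y$ which maps to $X'$. Let $W'$ and $H'$ be the closures of $W$ and $H$ in them. The square is the limit of the squares formed by the direct images of the constant sheaves on $X',Y',W',H'$.

By proper base change such a square is cartesian if $Y'\to X'$ is an isomorphism outside $W'$ and $H'$ is the preimage of $W'$. Pairs with this property are cofinal. Indeed, after enlarging a pair we may assume that $Y'$ is the blow-up of $X'$ in an ideal which restricts on $U$ to a power of $I$. Then we pass to $(X'_N,Y'_N)$ and use Lemma \ref{lem.tube}.
\end{proof}

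\begin{lem}\label{lem.snc}
Let $Z$ be smooth, with a strict normal crossings divisor. Let $Z^\circ$ be the complement of some of its components, and let $T$ be a union of other components. Then $T$ is $(T\cap Z^\circ)$--acyclic.
\end{lem}

\begin{proof}
For smooth $T$ this is Proposition \ref{prop.smooth}. Otherwise write $T=T_1\cup T_2$, with $T_1$ one component and $T_2$ the union of the rest. A superscript $\circ$ denotes intersection with $Z^\circ$. Consider the $T^\circ$--modifications in which the closures of $T_1^\circ$ and $T_2^\circ$ meet exactly in the closure of $T_1^\circ\cap T_2^\circ$. They are cofinal, by Lemma \ref{lem.tube} applied to the sum of the ideals of the two closures. So $\Rr_{T^\circ/T}$ satisfies Mayer--Vietoris for this closed cover. The intersection $T_1\cap T_2$ is a divisor of the same kind in $T_1$. We conclude by induction on the dimension and on the number of components.
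\end{proof}

\subsection{Quotients}

The next lemma is the classical argument of P.~A.~Smith.

\begin{lem}\label{lem.smith}
Let a finite group $G$ act on a cofiltered system of projective $k$--schemes $E_i$ of bounded dimension. If $\varinjlim H^*(E_i)=\Fp$, then $\varinjlim H^*(E_i/G)=\Fp$.
\end{lem}

\begin{proof}
The transfer reduces us to a Sylow $p$--subgroup, and induction reduces us to $G=\ZZ/p$. Let $T_i\subseteq E_i$ be the fixed locus. We omit the index to denote limits of cohomology groups. The equivariant cohomology $H_G^*(E,T)$ equals $H^*(E/G,T)$, which vanishes in large degrees. So for $r\gg0$
\[
\Fp=H_G^r(E)=H^r_G(T)=\bigoplus\nolimits_jH^j(T).
\]
Therefore $H^*(T)=\Fp$ and $H^*(E,T)=0$. It follows that $H^*(E/G,T)=H^*_G(E,T)=0$, and so $H^*(E/G)=\Fp$.
\end{proof}

\begin{cor}\label{cor.good}
Let $V'\subseteq Z$ be as in Theorem \ref{thm.galois} and let $G_0$ be a subgroup of the Galois group. Let $Z^\circ$ be the complement of a $G_0$--stable union of components of $Z-V'$. Put $Y=Z/G_0$, $Y^\circ=Z^\circ/G_0$ and $H=Y^\circ-V'/G_0$.
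\begin{enumerate}
\item If $Z'\to Z$ is an equivariant toroidal modification which is an isomorphism over $Z^\circ$, then $Z'/G_0$ is $F$--nilpotent, acyclic and $Y^\circ$--acyclic.
\item The closure of $H$ in $Y$ is $H$--acyclic.
\end{enumerate}
\end{cor}

\begin{proof}
Toroidal varieties are $F$--rational. By Lemma \ref{lem.tor}, the fixed locus on $Z'$ of a $p$--element $g\ne1$ is the preimage of a Cartier divisor on $Z$. So $Z'/G_0$ is $F$--nilpotent by Proposition \ref{prop.quot}.

A toroidal resolution $f$ of $Z'$ satisfies $Rf_*\Oo=\Oo$, hence $Rf_*\Fp=\Fp$ by the Artin--Schreier sequence. By Proposition \ref{prop.smooth}, $Z'$ is acyclic and $Z^\circ$--acyclic. By Lemma \ref{lem.snc}, the closure of $Z^\circ-V'$ in $Z$ is $(Z^\circ-V')$--acyclic.

In each of these three cases the equivariant blow-ups are cofinal. Their quotients, or the closures of $H$ in their quotients, are cofinal downstairs. A fiber over a closed point downstairs is homeomorphic to the quotient of a fiber upstairs by a stabilizer. Acyclicity can be tested at closed points, so Lemma \ref{lem.smith} finishes the proof.
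\end{proof}

\section{The $F$--nilpotent resolution}

\subsection{Construction}\label{sec.constr}

The induction forces us to allow singular and reducible $U$ at first.

\begin{prop}\label{prop.constr}
Let $X$ be a reduced proper $k$--scheme and $U$ a dense open subset. There is a $U$--admissible blow-up $X'\to X$ such that $X'$ is $U$--acyclic.
\end{prop}

\begin{proof}
By noetherian induction we assume the result for all compactifications of all proper closed subsets of $U$. By \cite{Ked} there is a nonempty irreducible open set $V\subseteq U$ which is finite \'etale over some $\Aff^n$. Put $W=U-V$. After an admissible blow-up, $X-U$ is the support of an effective Cartier divisor $D$. After a further one, by induction, $\ol W$ is $W$--acyclic.

Let $\mathfrak b$ be the ideal of $X-V$. Apply Theorem \ref{thm.galois} to $V\subseteq\Bl_{\mathfrak b}X$. Let $G_0$ be the Galois group of $V'$ over $V$, put $Y=Z/G_0$, and let $\pi:Y\to X$ be the induced map. Let $Z^\circ\subseteq Z$ be the preimage of $U$.

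We claim that $\pi$ is the blow-up of an ideal $I$ with zero set $X-V$. The quotient of $Z$ by the full Galois group is a projective compactification of $\Aff^n$. Line bundles on $\Aff^n$ are trivial, so pulling back gives an ample divisor $L$ on $Y$ supported outside $V$. For $r\gg0$, the variety $Y$ is the blow-up of the closure of $V$ in the fractional ideal $\pi_*\Oo(rL)$. For $s\gg0$ the product $I=\mathfrak b^s\pi_*\Oo(rL)$ lies in $\mathfrak b$. It has the same blow-up, since $\mathfrak b\Oo_Y$ is invertible.

We are now in the situation of Section \ref{sec.tubes}. Take $N\gg0$. Let $Y'$ be the normalization of $Y_N$. Let $X'$ be the normalization of $X_N$ in $U$, that is, the spectrum of the integral closure of $\Oo_{X_N}$ in $\Oo_U$. It is a $U$--admissible blow-up of $X_N$, namely of the ideal $\Oo_{X'}(-sD)$ for $s\gg0$. We get a morphism $\rho:Y'\to X'$. Let $W'\subseteq X'$ and $H'\subseteq Y'$ be the preimages of $\ol W\subseteq X_N$ and $\ol H\subseteq Y_N$. By Lemma \ref{lem.tube}, $\rho$ is an isomorphism outside $W'$, and $\rho^{-1}(W')=H'$.

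The set $H'$ supports a Cartier divisor and is finite over $\ol H$. So it has no component over $D$, and it is the closure of $H$. Since $X'$ is the union of $\rho(Y')$ and the closure of $W$, it follows that $W'$ is the closure of $W$. Now $\ol W$ is $W$--acyclic, and $\ol H$ is $H$--acyclic by Corollary \ref{cor.good}. Hence the finite modifications $W'\to\ol W$ and $H'\to\ol H$ have geometrically connected fibers. They are thus universal homeomorphisms, so $W'$ is $W$--acyclic and $H'$ is $H$--acyclic.

Finally, $I+\Oo(-ND)$ is a locally monomial ideal on $Z$. Its normalized blow-up $Z'$ is toroidal, and $Y'=Z'/G_0$. So $Y'$ is $Y^\circ$--acyclic by Corollary \ref{cor.good}. The constant sheaves on $X',Y',W',H'$ give a homotopy cartesian square on $X'$. It maps to the square of Proposition \ref{prop.mv}, formed on $X'$. The map is an isomorphism at three corners, hence also at the fourth.
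\end{proof}

\subsection{The singularities along the tube}

\begin{theorem}\label{thm.main}
Let $X$ be a variety and $U$ a nonempty smooth open subset. There is a $U$--admissible blow-up $X'\to X$ such that $X'$ is normal, $F$--nilpotent and acyclic.
\end{theorem}

By Nagata's theorem we may assume that $X$ is proper, of dimension $n$. We keep all the notation of Section \ref{sec.constr}. Let $m$ be a common multiple of the multiplicities of the divisor of $I$ on $Z$. We take $N=mN'$ with $N'$ sufficiently large.

The variety $X'$ is normal because $U$ is. It is acyclic by Propositions \ref{prop.smooth} and \ref{prop.constr}. It is $F$--nilpotent on $U$, and by Corollary \ref{cor.good} also on $X'-W'=Y'-H'$. It remains to check the two conditions of (F2) at the points of $W'$ which lie over $D$.

Cover $X$ by finitely many affine open sets $\Spec A$ on which $D$ has an equation $\lambda$, and work over one of them. Let $B$ be the normalization of $A[I/\lambda^N]$. Then $\Spec B$ is an open neighborhood of $W'$ in $X'$, and $B[1/\lambda]=A[1/\lambda]$ is regular. The first condition of (F2) holds because the tube is thin.

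\begin{lem}\label{lem.top}
For $N\gg0$ we have $\sigma_B=\tau_B$.
\end{lem}

\begin{proof}
Since $\tau_B$ is a nonzero $C$--stable $A$--module, it contains $\tau_A$. Fix $0\ne g\in I$. By (F1), applied to $A[1/\lambda]$, there are $e$ and $a$ such that $\lambda^a\tau_A\subseteq C^e(g\tau_A)$. These integers do not depend on $N$. For $N\ge p^e(a+1)$ the element $g\lambda^{-p^e(a+1)}$ lies in $B$, so
\[
\tau_B\supseteq C^e\bigl(g\lambda^{-p^e(a+1)}\tau_A\bigr)=\lambda^{-a-1}C^e(g\tau_A)\supseteq\lambda^{-1}\tau_A .
\]
On the other hand, $\sigma_B/\tau_B$ is supported on $W'$, which is finite over $A$. So it is a finitely generated $A$--module. As $\sigma_B\subseteq\tau_A[1/\lambda]$, we get $\sigma_B\subseteq\tau_B+\lambda^{-b}\tau_A$ for some $b$. For $p^r\geq b$ it follows that
\[
\sigma_B=C^r(\sigma_B)\subseteq\tau_B+\lambda^{-1}\tau_A=\tau_B. \qedhere
\]
\end{proof}

For the second condition we show that the divisor $\Delta=\{\lambda=0\}\subseteq\Spec B$ is a cone over a family with trivial cohomology. This is where the preparation of $\ol W$ is used.

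\begin{lem}\label{lem.fibers}
Every geometric fiber of $\ol H\to\ol W$ has the $\Fp$--cohomology of a point.
\end{lem}

\begin{proof}
Consider the maps $\Rr_{U/X}\to R\pi_*\Rr_{Y^\circ/Y}\to R\pi_*\Rr_Y=\Rr_X$. The composite is an isomorphism by Proposition \ref{prop.smooth}. The second map is one by Corollary \ref{cor.good}. So the top arrow in Proposition \ref{prop.mv} is an isomorphism, and hence so is the bottom arrow. Since $\ol W$ is $W$--acyclic and $\ol H$ is $H$--acyclic, the bottom arrow is $\mathbb F_{p,\ol W}\to R\pi_*\mathbb F_{p,\ol H}$.
\end{proof}

\begin{lem}\label{lem.cone}
There are a finitely generated graded $k$--algebra $Q=\bigoplus_{j\ge0}Q_j$ and a finite universal homeomorphism $\Delta\to\Spec Q$ which maps $\Delta\cap W'$ onto the vertex $\Spec Q_0$. They can be chosen so that
\[
R\Gamma(\Proj Q,\Oo_\perf)=Q_{0,\perf}.
\]
\end{lem}

\begin{proof}
Let $P$ be the integral closure of $A[It^m]$ in $k(X)[t]$. It is a finitely generated graded ring, and $\Proj P$ is the part of $Y$ over $\Spec A$. The substitution $t\mapsto\lambda^{-N'}$ defines a finite morphism $\iota:\Spec B\to\Spec P$. The preimage of the vertex is $W'$.

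We claim that $\iota$ is injective on geometric points. On $W'$ this holds because $W'\to\ol W$ is a universal homeomorphism. Away from the vertex, $\iota$ is the quotient by $G_0$ of the analogous morphism formed over $Z$. So it suffices to show that the latter is a closed immersion.

Use \'etale coordinates on $Z$. Let the $y_i$ define the boundary components which meet $Z^\circ$, and let the $z_j$ define the others. Up to units, $I$ is generated by $y^az^c$ and $\lambda=z^d$. All $a_i$ and $d_j$ are positive, and we may assume that $Nd_j>c_j$. The normalization of $\Oo_Z[I/\lambda^N]$ is spanned over $\Oo_Z$ by the Laurent monomials $y^\alpha z^\beta$ such that
\[
\alpha\ge ra\quad\text{and}\quad\beta\ge r(c-Nd)\quad\text{for some real } r\ge0 .
\]
Increasing $r$ weakens the second condition. So we may take $r=\min_i\alpha_i/a_i$, or a large integer if there are no $y_i$. Then $mr$ is an integer. The element $y^\alpha z^{\beta+rNd}t^{mr}$ is integral over $\Oo_Z[It^m]$, and it maps to a unit times $y^\alpha z^\beta$. This proves the claim.

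Put $E=\ol H\cap\pi^{-1}(D)$. It is the image of the union of the strata $\{y_i=z_j=0\}$, so it is empty or of pure dimension $n-2$. The local description shows that the image of $\Delta-W'$ in $Y$ lies in $E$. The image is dense in $E$, because the blow-up of $(y_i^{a_i},z_j^{Nd_j-c_j})$ has an exceptional divisor over each such stratum. Now $\Delta$ has pure dimension $n-1$, while $\dim(\Delta\cap W')\le n-2$. The cone over $E$ in $\Spec P$ also has pure dimension $n-1$. Hence $\iota(\Delta)$ is exactly this cone. Let $Q$ be its coordinate ring.

Then $\Proj Q=E$, and $\Spec Q_0\to\ol W\cap D$ is a universal homeomorphism. By Lemma \ref{lem.fibers}, the morphism $f:\Proj Q\to\Spec Q_0$ satisfies $Rf_*\Fp=\Fp$. The Riemann--Hilbert functor of \cite{BL} takes $\Fp$ to $\Oo_\perf$ and commutes with the higher direct images of proper morphisms of finite presentation \cite[Section 10.5]{BL}. So $Rf_*\Oo_\perf=\Oo_\perf$.
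\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
By Lemma \ref{lem.top}, only the second condition of (F2) can fail. Suppose that it does. Let $x\in\Delta\cap W'$ be a generic point of the locus where it fails, with local ring $(R,\m)$. By (F3), some $M=H^i_\m(R_\perf)$ is a nonzero finite dimensional vector space over the residue field of $R_\perf$.

Put $J=(\lambda^{1/p^\infty})\subseteq R_\perf$. Then $H^i_\m(J)$ is a direct limit of copies of $M$, under multiplication by positive powers of $\lambda$. So it is zero, and $M$ injects into $H^i_\m(R_\perf/J)$.

Localize $Q_0$ at the image of $x$, and let $\mathfrak n$ be the homogeneous maximal ideal of $Q$. By Lemma \ref{lem.cone},
\[
H^i_\m(R_\perf/J)=H^i_{\mathfrak n}(Q_\perf).
\]
This module is graded by $\ZZ[1/p]$. Frobenius acts on it injectively and multiplies degrees by $p$. The triangle
\[
R\Gamma_{Q_+}(Q_\perf)_0\to Q_{0,\perf}\to R\Gamma(\Proj Q,\Oo_\perf)
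\]
shows that $R\Gamma_{Q_+}(Q_\perf)_0=0$. Taking local cohomology at the maximal ideal of $Q_0$, we find that $H^i_{\mathfrak n}(Q_\perf)$ vanishes in degree zero.

The image of $M$ is finitely generated over $Q_{0,\perf}$, since this ring has the same residue field as $R_\perf$. So its elements involve only finitely many degrees. But the image is stable under Frobenius, and the iterates of a nonzero element involve degrees $p^ej$ for some $j\ne0$ and all $e$. This contradiction proves the theorem.
\end{proof}

\subsection{Consequences}

The corollary of the introduction is Theorem \ref{thm.main} applied to an arbitrary compactification. In terms of $D$--modules the theorem reads as follows.

\begin{cor}
Let $X$ be a closed subvariety of a smooth quasi-projective variety $M$. There is a normal closed subvariety $X'$ of some $M'=M\times\PP^r$ such that the projection $f:X'\to X$ is an isomorphism over the smooth locus of $X$, and
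\[
R\underline\Gamma_{X'}(\Oo_{M'})=\Ll(X',M')[-c'],\qquad c'=\operatorname{codim}X'.
\]
One can take $X'$ acyclic, and then $Rf_*\Fp$ does not depend on the choice of $X'$.
\end{cor}

\begin{proof}
A blow-up of $X$ embeds in some $X\times\PP^r$, and $F$--nilpotence is equivalent to \eqref{eq.star}. If $X'$ is acyclic, then $Rf_*\Fp=\Rr_X$.
\end{proof}

We close with the limits of the method. A local ring is $F$--rational if and only if it is $F$--nilpotent and $F$--injective. So all that separates $X'$ from an $F$--rational model is local cohomology killed by a power of Frobenius. Our arguments take place on the perfection and do not control these classes. In particular we do not claim that $X'$ is Cohen--Macaulay. We also do not know whether $X'\to X$ can be chosen to be an isomorphism over the whole $F$--nilpotent locus. The smoothness of $U$ enters the proof in an essential way through Proposition \ref{prop.smooth}.

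\end{document}
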